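\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathsf C}
\newcommand{\sg}{\mathsf g}
\newcommand{\sd}{\mathsf d}
\newcommand{\dd}{\mathrm d}
\newcommand{\bb}{\bar b}
\newcommand{\bP}{\bar\Phi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
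\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\title[The isotropic KPZ equation: power-law fluctuations]{The isotropic KPZ equation without Cole--Hopf:\\ power-law fluctuations in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional KPZ equation
\[
\partial_tH=\tfrac12\Delta H+\langle\nabla H,Q\nabla H\rangle+\xi ,
\]
driven by a sequence of independent, spatially smooth Gaussian kicks. Wolf predicted that its fluctuations are logarithmic when $\det Q\le0$ and follow a power law when $\det Q>0$. We prove the second half of this prediction. For every $Q$ with $\det Q>0$ and every non-zero noise strength, the variance of the height grows at least like a power of time, and the variance of height differences grows at least like a power of the distance, uniformly in large times. The powers depend neither on $Q$ nor on the noise. Unless $Q$ is a multiple of the identity, the equation is not linearised by the Cole--Hopf transformation, and no invariant measure is known for it. We use neither. The proof shows that the optimal path of the associated control problem lies in a polynomially sparse set which can be recognised from the noise on one side in time.
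\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The standard continuum model for an interface that grows randomly over a $d$-dimensional substrate is the equation of Kardar, Parisi and Zhang \cite{KPZ},
\begin{equation}\label{e:formal}
\partial_tH=\nu\Delta H+\langle\nabla H,Q\nabla H\rangle+\sqrt D\,\xi .
\end{equation}
Here $\xi$ is a noise with short-range correlations, and the symmetric matrix $Q$ represents the Hessian of the growth velocity as a function of the slope. Two exponents summarise the large-scale behaviour. The height at a point should fluctuate like $t^\beta$, and the difference of heights at distance $|x|$ like $|x|^\alpha$. For $d=2$ the linear equation has logarithmic fluctuations, so that $\alpha=\beta=0$, and the nonlinearity is marginal. From a one-loop computation, Wolf \cite{Wolf} predicted that the sign of $\det Q$ decides its effect. The exponents should remain zero if $\det Q\le0$ (the anisotropic class) and should be strictly positive if $\det Q>0$ (the isotropic class), however weak the noise. Simulations in the isotropic class give $\beta\approx0.24$ and $\alpha\approx0.39$ \cite{HH}.

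On the anisotropic side, Cannizzaro, Erhard and Toninelli \cite{CET} treated $Q=\lambda\,\mathrm{diag}(1,-1)$, for which the Gaussian Free Field is stationary. At fixed coupling they proved that the variance of the height increment is $O(\log t)$, while the diffusivity diverges essentially as $\sqrt{\log t}$. Their generator method has since produced Gaussian limits for this equation at weak coupling \cite{CETw}, and at fixed coupling for the two-dimensional stochastic Burgers equation \cite{CMT} and the asymmetric exclusion process \cite{Mou}. In all these works the invariant measure is explicit.

Results on the isotropic side concern $Q=\lambda\,\mathrm{Id}$, when the Cole--Hopf transformation turns $H$ into the free energy of a directed polymer. If the coupling is sent to zero with the regularisation, the fluctuations are Gaussian below a critical threshold \cite{CD,Gu,CSZ}, and a non-Gaussian process has recently been constructed at the threshold \cite{Crit}. At fixed coupling the quenched and annealed free energies differ \cite{Lac}, and the size of the gap is now known up to constants at high temperature \cite{BN}; see also \cite{BCT}. These results do not give a positive exponent. The classical route to lower bounds \cite{WA,NP,Piza} leads to $2\beta\ge1-d\zeta$, where $\zeta$ is the wandering exponent. Together with the scaling relation $\beta=2\zeta-1$ \cite{Cha,AD}, it gives $\beta>0$ for $d=1$ and only $\beta\ge0$ for $d=2$. We know of no published power-law lower bound for \eqref{e:formal} in $d=2$.

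The purpose of this paper is to prove $\alpha,\beta>0$ on the whole isotropic side $\{\det Q>0\}$. Apart from the multiples of the identity, these equations have no polymer representation, and they have no time-reversal symmetry that we could use.

\subsection{The isotropic KPZ equation and the main results}

We regularise the noise by smoothing it in space and concentrating it at integer times, as in the work of Bakhtin and Li on the Burgers equation \cite{BL}. The nonlinearity is left as it is. Let $\varrho\in C_c^\infty(\R^2)$ be non-negative and not identically zero, let $(w_n)_{n\in\Z}$ be independent white noises on $\R^2$, and put $\xi_n=\varrho*w_n$. The noise strength is contained in $\varrho$. We study
\begin{equation}\label{e:kpz}
\partial_tH=\tfrac12\Delta H+\langle\nabla H,Q\nabla H\rangle+\sum_{n\ge0}\delta(t-n)\,\xi_n(x),\qquad H(0,\cdot)=0,\quad x\in\R^2 .
\end{equation}
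For integer $n$, $H(n,\cdot)$ denotes the profile just before the kick $\xi_n$. Between kicks, $H$ is the solution of at most linear growth of the deterministic equation.

Our first result concerns the growth exponent.

\begin{theorem}\label{t:growth}
There is a universal constant $\chi>0$ with the following property. Let $Q$ be symmetric with $\det Q>0$ and let $\varrho$ be as above. Then there is $t_1=t_1(Q,\varrho)$ such that, for all integers $t\ge t_1$ and $t_0\ge0$,
\[
\Var\big(H(t_0+t,0)-H(t_0,0)\big)\ \ge\ \E\Var\big(H(t_0+t,0)\,\big|\,H(t_0,\cdot)\big)\ \ge\ t^{2\chi}.
\]
In particular, $\Var H(t,0)\ge t^{2\chi}$.
\end{theorem}

The bound is uniform in $t_0$, so it also describes an interface that has already been growing for an arbitrarily long time. Since $\E|\nabla H(n,0)|^2$ is bounded (Lemma \ref{l:energy}), the same power law holds for $H$ tested against a smooth compactly supported function of non-zero mass. This is the observable for which \cite{CET} proves an upper bound of order $\log t$ in the anisotropic case.

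The second result concerns the roughness exponent.

\begin{theorem}\label{t:rough}
In the same setting there is $r_1=r_1(Q,\varrho)$ such that, for all $|x|\ge r_1$ and all integers $t\ge|x|^{1/2}$,
\[
\E\big(H(t,x)-H(t,0)\big)^2\ \ge\ |x|^{\chi}.
\]
\end{theorem}

Thus $\beta\ge\chi$ and $\alpha\ge\chi/2$ throughout the isotropic class, which separates it from the logarithmic class at every coupling.

\begin{remark}
Our value of $\chi$ is extremely small. The exponents are expected to be the same for all $Q$ with $\det Q>0$. We prove a common positive lower bound, not equality. We do not treat noise that is white in continuous time.
\end{remark}

Let us describe the proof. The height is the value of a stochastic control problem, whose optimal path we call $X$. Suppose that $X_s$ lies, with positive probability, in a set of density $p$ determined by the noise before time $s$, or by the noise after time $s$. Then the standard deviation of the height is at least of order $p^{-1/3}$ (Lemma \ref{l:var}). For $p=1$ this is the borderline argument of \cite{WA,NP}. The task is to find such sets with $p$ polynomially small. That the environment reveals the path is also the theme of the change-of-measure arguments in \cite{Lac,BCT}.

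Let $\bb(n)$ measure the deviations from linear growth, up to time $n$, of the problem in which both ends of the path are pinned. Consider a range of time scales of logarithmic length $w\gg1$ on which $\bb$ stays of one order $b$. The height is a convex function of the noise, and we use Ehrhard's inequality in two opposite ways. It shows that segments of path which are better than average by a large multiple of $b$ occur with probability at least $e^{-Cw}$. The optimal path must do as well as a competitor using one of them, and so the landscape before or after $X_s$ is higher than usual by $b$. Ehrhard's inequality also shows that, at a fixed point, such an excess has probability at most $e^{-cw}$. If $\bb$ grows more slowly than a small power, these ranges cover a positive fraction of all scales, and the small probabilities multiply. If $\bb$ grows faster, a single scale suffices.

Without the Cole--Hopf transformation there is no Gibbs measure. We replace it by a pair of inequalities at two different temperatures (Lemma \ref{l:two}). They allow us to cut the optimal path at the price of an error of order $\log t$. This is harmless only once $\bb(t)\gg\log t$. We must therefore first prove that the equation leaves the weak coupling regime (Proposition \ref{p:start}), and we do so without the annealed partition function on which the polymer arguments rest.

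The use of Ehrhard's inequality \cite{Ehr} to control a convex functional on the scale of its own fluctuations follows Paouris and Valettas \cite{PV}. Gaussian convexity is also an input of \cite{Crit}. Lemma \ref{l:alex} is in the spirit of Alexander \cite{Ale}. Multiscale arguments based on a fluctuation scale of unknown growth appear in \cite{BSS,AB}, where they give concentration and upper bounds for first-passage percolation.

\subsection*{Organization of the article}
Section \ref{s:prel} introduces the control problem and the Gaussian tools, and relates the variance to sparse sets. Section \ref{s:pin} studies the pinned problem. Section \ref{s:core}, the core of the paper, shows that $\bb$ is superlogarithmic and constructs the sparse sets. Theorems \ref{t:growth} and \ref{t:rough} are proved in Section \ref{s:main}. The appendix contains an elementary selection of scales.

\subsection*{Notation}
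Constants $c,C$ may depend on $Q$ and $\varrho$, whereas $\sC$ denotes an absolute constant. All of them may change from line to line. We write $\Phi$ for the standard normal distribution function, $\bP=1-\Phi$, $\KL$ for relative entropy and $\Ent$ for Shannon entropy. The symbol $\avg$ denotes the arithmetic mean over a set of integers, and $u_\pm=\max(\pm u,0)$.

\section{Preliminaries}\label{s:prel}

Changing $H$ into $-H$ if necessary, we assume that $Q$ is positive definite. A linear change of the space variable, which preserves the form of the noise, turns \eqref{e:kpz} into
\[
\partial_tH=\tfrac12\tr(A\nabla^2H)+\tfrac12|\nabla H|^2+\sum_{n\ge0}\delta(t-n)\xi_n,\qquad A=(2Q)^{-1}.
\]
Let $a_-\le a_+$ be the eigenvalues of $A$ and let $\sg$ be the centred Gaussian density with covariance $A$. The covariance function $R$ of a kick is non-negative and compactly supported, with $R(0)>0$. We will often use that the law of the kicks is unchanged when each of them is translated by its own deterministic vector. We call such a map a \emph{shear}.

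\subsection{The control problem}

A \emph{control} is a process $\dd X_r=\alpha_r\dd r+\sqrt A\,\dd B_r$ on some filtered space, where $B$ is a Brownian motion and $\alpha$ is adapted and square integrable. For frozen kicks, its \emph{payoff} on $[m,n]$ is the expectation of
\[
\sum_{m<k\le n}\xi_k(X_k)-\frac12\int_m^n|\alpha_r|^2\dd r .
\]
Let $U_{m,n}[f](x)$ be the supremum of the payoff plus the mean of $f(X_n)$ over controls with $X_m=x$, and put $U_{m,n}=U_{m,n}[0]$. If $\cS f$ denotes the same quantity for a unit time interval without kicks, then $U_{m,n}[f]=\cS(\xi_{m+1}+U_{m+1,n}[f])$. The operator $\cS$ is the time-one flow of the deterministic equation \cite{FS,DL}. Reversing the order of the kicks therefore identifies $H(n,\cdot)$ with $U_{0,n}$.

Adding the constant drifts $\mp z$ to a control shows that $\cS f(x+z)+\cS f(x-z)\ge2\cS f(x)-|z|^2$. Hence
\begin{equation}\label{e:semi}
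\cS f+\tfrac12|\cdot|^2\ \text{ is convex},\qquad\text{and so}\qquad\cS f\le\sg*\cS f+C .
\end{equation}
The constant drift $y-z$ gives
\begin{equation}\label{e:const}
\cS f(z)\ge\sg*f(y)-\tfrac12|y-z|^2\qquad\text{for all }y,z.
\end{equation}

Let $f$ be continuous with at most linear growth, as the kicks almost surely are. The value function $u(r,x)$ is a classical solution between integer times. At a time distance $h$ before a kick, semiconvexity and linear growth bound its gradient by a constant times $1+\sqrt{(1+|x|)/h}$. The feedback $\alpha=\nabla u$ thus defines a diffusion, whose law we call $P^*$. By It\^o's formula, a control with the same starting point falls short of the value by exactly $\frac12E\int|\alpha-\nabla u|^2\dd r$.

\begin{lemma}\label{l:two}
Let $U$ be the value of such a problem, and include the terminal term in the payoff.
\begin{enumerate}[label=(\roman*)]
\item If $\KL(P|P^*)<\infty$, some control with law $P$ has payoff at least $U-a_+\KL(P|P^*)$.
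\item Every control with law $P$ has payoff at most $U-a_-\KL(P|P^*)$.
\item If $U^\phi$ is the value when the mean of a path functional $\phi(X)$ is added to the payoff, then
\[
a_+\log E^*e^{\phi/a_+}\le U^\phi-U\le a_-\log E^*e^{\phi/a_-}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=\alpha-\nabla u$. By Girsanov's theory \cite{Leo}, $\KL(P|P^*)\le\frac12E\int\langle\eta,A^{-1}\eta\rangle$ for every control, and every law of finite entropy is realised by a control for which equality holds. Since $a_-\langle\eta,A^{-1}\eta\rangle\le|\eta|^2\le a_+\langle\eta,A^{-1}\eta\rangle$, we get (i) and (ii). The Gibbs variational principle then gives (iii).
\end{proof}

When $a_-=a_+$, statement (iii) is the Cole--Hopf formula. In general it is all that remains of it.

\begin{lemma}\label{l:energy}
The sequence $e(n)=\E U_{0,n}(0)$ is non-negative and superadditive. Moreover, $e(n+1)-e(n)\le C$ and $\E|\nabla U_{0,n}(0)|^2\le C$.
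\end{lemma}

\begin{proof}
The zero control gives $e\ge0$. Using the optimal control of $U_{0,m}$ in $U_{0,m}[U_{m,m+n}]$ gives superadditivity, by independence and stationarity. Next, the problem on $[0,n+1]$ without the last kick has value $U_{0,n}(0)$. Lemma \ref{l:two}(iii) with $\phi=\xi_{n+1}(X_{n+1})$ and Jensen's inequality give $e(n+1)-e(n)\le R(0)/(2a_-)$. Finally, let $p=\nabla U_{1,n+1}(0)$. By \eqref{e:const} with $y=p/2$ and \eqref{e:semi},
\[
U_{0,n+1}(0)\ge\sg*\xi_1(p/2)+U_{1,n+1}(0)+\tfrac14|p|^2-C .
\]
Take expectations, using that $\xi_1$ is independent of $p$.
\end{proof}

We set $\gamma=\lim e(n)/n\ge0$ and $\Delta_n=\gamma n-e(n)\ge0$.

\subsection{Gaussian convexity and entropy}

The values that we meet are suprema of affine functions of the noise. The \emph{quantile function} of such a variable $F$ is $\psi(k)=\inf\{u:\P(F\le u)\ge\Phi(k)\}$. Thus $F$ has the law of $\psi$ evaluated at a standard normal variable, and $\psi(0)$ is a median. The following lemma will also be applied conditionally on part of the noise.

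\begin{lemma}\label{l:ehr}
If $F$ is a value which depends on $n$ kicks, then $\psi$ is convex and $C\sqrt n$-Lipschitz. In particular $\psi(0)\le\E F$ and, for $k_0>0$ and $\sigma=(\psi(k_0)-\psi(0))/k_0$,
\[
|\psi(k)-\psi(0)|\le\sigma|k|\quad\text{for }k\le k_0,\qquad\psi(k)-\psi(0)\ge\sigma k\quad\text{for }k\ge k_0 .
\]
\end{lemma}

\begin{proof}
Ehrhard's inequality states that $\Phi^{-1}$ of a Gaussian measure is concave under convex combinations of convex sets. It implies that $u\mapsto\Phi^{-1}(\P(F\le u))$ is concave; see \cite[Theorem 4.4.1]{Bog} or \cite[Section 2]{PV}. The affine functions defining $F$ have gradients of norm at most $\sqrt{nR(0)}$, so the Lipschitz bound follows from Gaussian isoperimetry.
\end{proof}

\begin{lemma}\label{l:ent}
\begin{enumerate}[label=(\roman*)]
\item A $\Z^2$-valued random variable $\omega$ satisfies $\Ent(\omega)\le\sC+3\E\log(1+|\omega|)$.
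\item Let $\cE$ be a $\sigma$-field. Let the families $(\zeta_i(l))_l$, $1\le i\le K$, indexed by a countable set, be independent of each other and of $\cE$, with $\E e^{\zeta_i(l)}\le2$. Then every random index $\Gamma$ satisfies
\[
\sum_i\E\zeta_i(\Gamma)\le\Ent(\Gamma|\cE)+K\log2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), compare with the law proportional to $(1+|\omega|)^{-3}$. For (ii), let $\pi$ be the conditional law of $\Gamma$ given $\cE$. Then $\E[\pi(\Gamma)e^{\sum_i\zeta_i(\Gamma)}]\le\E\sum_l\pi(l)e^{\sum_i\zeta_i(l)}\le2^K$, and Jensen's inequality concludes.
\end{proof}

Here is a crude consequence. Let $F(l)$ be values depending on at most $n$ kicks, with medians $m(l)$, and let $\Ent(\Gamma)\le C\log n$. Taking $K=1$ and $\zeta=c(F-m)^2/n$ gives
\begin{equation}\label{e:crude}
\E\big(F(\Gamma)-m(\Gamma)\big)^2\le Cn\log n .
\end{equation}

\subsection{The optimal path and the variance}

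Fix integers $t\ge2$ and $t_0\ge0$, and put
\[
\ell=t+t_0,\qquad Z=U_{0,\ell}(0),\qquad\cE=\sigma(w_k:k>t),\qquad V^2=\E\Var(Z|\cE).
\]
Theorem \ref{t:growth} says that $V\ge t^\chi$. The Gaussian Poincar\'e inequality gives $V\le C\sqrt t$.

From now on $X$ is the optimal diffusion for $Z$, with quenched law $P^*$. Fix $\kappa>0$ such that $R\ge R(0)/2$ on the ball of radius $4\kappa$, and let $\bL=\kappa\Z^2$. For each integer $s$, let $Y_s$ be a corner of the cell of $\bL$ containing $X_s$, chosen with fresh randomness in such a way that its conditional mean is $X_s$. This randomness is included in $P^*$. The symbols $\P,\E$ refer to the joint law of the noise, $X$ and $Y$.

\begin{lemma}\label{l:spread}
Let $v=\E[\nabla U_{0,\ell}(0)|\cE]$. For $0\le s<s'\le t$ and $n=s'-s$,
\[
\E|X_{s'}-X_s-nv|\le C\sqrt{n(1+V)} .
\]
In particular, $\E|X_s|\le Ct$ for $s\le t$.
\end{lemma}

\begin{proof}
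Let $\bar U(x)=\E[U_{0,\ell}(x)|\cE]$. Displace a path by $\pm z(1-r/t)_+$ at time $r$ and shear the kicks accordingly. This shows that $\bar U+|\cdot|^2/2t$ is convex. By \eqref{e:semi} and stationarity, $v$ is a subgradient of this function at $0$ and $\E v=0$. Hence $\bar U(x)-\bar U(0)-v\cdot x+|x|^2/2t$ is non-negative and has mean $|x|^2/2t$, so that
\[
\E|\bar U(x)-\bar U(0)-v\cdot x|\le|x|^2/t .
\]
Let $Z^\theta$ be the value with the additional functional $\theta\cdot(X_{s'}-X_s)$. Complete the square in $\alpha$ and displace the path by $\theta(s'-\max(r,s))_+$. We find that, given $\cE$, $Z^\theta$ has the law of $U_{0,\ell}(n\theta)+n|\theta|^2/2$. Therefore
\[
\E|Z^\theta-Z-n\theta\cdot v|\le2V+2n|\theta|^2 .
\]
By Lemma \ref{l:two}(iii), $Z^\theta-Z-n\theta\cdot v\ge a_+\log E^*\exp(\theta\cdot(X_{s'}-X_s-nv)/a_+)$. Taking for $\theta$ the four coordinate vectors of length $\lambda$ gives
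\[
\E|X_{s'}-X_s-nv|\le C(1+V+n\lambda^2)/\lambda .
\]
Optimise over $\lambda$. The last claim follows from $\E|v|\le C$ and $V\le C\sqrt t$.
\end{proof}

Let $\rho_s$ be the law of $X_s$ under $P^*$. The optimal control provides a subgradient of the convex function $Z$. Hence the Malliavin derivative of $Z$ with respect to $w_s$ is $\int\varrho(x-\cdot)\rho_s(\dd x)$.

\begin{lemma}\label{l:cov}
If $\phi$ is $1$-Lipschitz, then
\[
\E\big|\Cov\big(\phi(U_{0,\ell}(x)),\phi(U_{0,\ell}(x'))\,\big|\,\cE\big)\big|\le Ct^2/|x-x'| .
\]
\end{lemma}

\begin{proof}
We use the Gaussian interpolation formula for covariances. It bounds the left side by an average, over pairs of correlated copies of the noise, of $\sum_{s\le t}\E R(X_s-X'_s)$. Here $X$ and $X'$ are the optimal paths from $x$ and $x'$ in the two copies. For large $|x-x'|$, a summand vanishes unless one of the paths has moved by $|x-x'|/3$. By Lemma \ref{l:spread}, this has probability at most $Ct/|x-x'|$. For bounded $|x-x'|$ the sum is at most $Ct$.
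\end{proof}

We call a family of random sets $B_s\subset\bL$ \emph{one-sided} if either every $B_s$ is measurable with respect to $\cF_s=\sigma(w_k:k<s)\vee\cE$, or every $B_s$ is measurable with respect to $\cF_s=\sigma(w_k:k>s)$.

\begin{lemma}\label{l:var}
Let $(B_s)_{1\le s\le t}$ be one-sided.
\begin{enumerate}[label=(\roman*)]
\item $V^2\ge c\sum_s\P(Y_s\in B_s)^2/\E|B_s|$.
\item Suppose that $\P(y\in B_s|\cE)\le p$ for all $y$ and $s$, and that $\avg_{s\in[s_0,2s_0]}\P(Y_s\in B_s)\ge\eta$, where $1\le s_0\le t/2$. Then $V^2(1+V)\ge c\,\eta^4/p$.
\item $V^2(1+V)\ge c\log t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reveal $w_1,\dots,w_t$ in increasing order in the first case and in decreasing order in the second. Project the martingale increment at step $s$ on the first chaos of $w_s$. With $\bar\rho_s=\E[\rho_s|\cF_s]$, this gives
\[
V^2\ge\sum_s\E\iint R(x-x')\bar\rho_s(\dd x)\bar\rho_s(\dd x')\ge c\sum_s\E\sum_{y\in\bL}\P(Y_s=y|\cF_s)^2 ,
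\]
by the choice of $\kappa$. The Cauchy--Schwarz inequality yields (i).

For (ii), intersect $B_s$ with the ball of centre $sv$ and radius $C\sqrt{s(1+V)}/\eta$. By Lemma \ref{l:spread}, this loses probability at most $\eta/2$. The intersection has expected cardinality at most $Cps_0(1+V)/\eta^2$, so (i) applies. For (iii), use these balls themselves, with $\eta=1$, for all $s\le t$.
\end{proof}

\section{The pinned problem}\label{s:pin}

\subsection{Cutting the optimal path}

For $m<n$ define
\begin{align*}
W_{m,n}(x,y)&=\sg*U_{m,n-1}\big[-\tfrac12|\cdot-y|^2\big](x)+\sg*\xi_n(y),\\
G_n(y)&=U_{0,n-1}\big[-\tfrac12|\cdot-y|^2\big](0)+\sg*\xi_n(y),\qquad F_n=\sg*U_{n,\ell}.
\end{align*}
Thus $W_{m,n}(x,y)$ is the best payoff of a control that starts with law $\sg(\cdot-x)$ and uses the constant drift $y-X_{n-1}$ in its last step. Such a control ends with law $\sg(\cdot-y)$. By \eqref{e:semi}, $G_n(y)\le W_{0,n}(0,y)+C$. By \eqref{e:const}, for all choices of points,
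\begin{equation}\label{e:super}
\begin{gathered}
W_{m,n}(x,y)+W_{n,p}(y,z)\le W_{m,p}(x,z),\qquad G_m(x)+W_{m,n}(x,y)\le G_n(y),\\
W_{m,n}(x,y)+F_n(y)\le F_m(x),\qquad G_n(y)+F_n(y)\le Z .
\end{gathered}
\end{equation}
Write
\[
W_{m,n}(x,y)=\gamma(n-m)-\frac{|x-y|^2}{2(n-m)}+N_{m,n}(x,y).
\]
Subtracting the straight line from $x$ to $y$ from the path shows that $N_{m,n}(x,y)$ equals $N_{m,n}(0,0)$ evaluated in sheared kicks. Its law therefore depends only on $n-m$. This remains true when $x$ and $y$ are functions of the kicks outside $(m,n]$, and $N_{m,n}(x,y)$ is then independent of those kicks.

Let $N_n$ have the law of $N_{0,n}(0,0)$ and let $\psi_n$ be its quantile function. We have $\psi_n(0)\le\E N_n\le-\Delta_n\le0$. Our fluctuation scale is
\[
b(n)=\E(N_n)_-,\qquad\bb(T)=\max_{1\le n\le T}b(n).
\]
Since $\E(N_n)_+\le b(n)$, Markov's inequality gives
\begin{equation}\label{e:markov}
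\P(N_n<-\lambda b(n))\le1/\lambda,\qquad\P(N_n>\lambda b(n))\le1/\lambda .
\end{equation}
All maxima over $\bL$ below are attained, because of the parabolic terms and the Gaussian tails in Lemma \ref{l:ehr}.

For times $1\le s_1<\dots<s_j\le t$, the \emph{defect}
\[
\sd=Z-G_{s_1}(Y_{s_1})-\sum_{i<j}W_{s_i,s_{i+1}}(Y_{s_i},Y_{s_{i+1}})-F_{s_j}(Y_{s_j})
\]
is non-negative by \eqref{e:super}. The next lemma replaces the Markov property of the polymer measure.

\begin{lemma}\label{l:cut}
If $j\le5$ and $s_{i+1}-s_i\ge2$, then $\E\sd\le C\log t$ and $\P(E^*\sd>C\log t)\le t^{-10}$.
\end{lemma}

\begin{proof}
Freeze the kicks, put $\mathbf Y=(Y_{s_i})_i$, and let $P_{\mathbf y}$ be the law of $X$ given $\mathbf Y=\mathbf y$. The average of $\KL(P_{\mathbf y}|P^*)$ over $\mathbf y$ is at most the quenched entropy $\Ent^*(\mathbf Y)$. By Lemma \ref{l:two}(i), the laws $P_{\mathbf y}$ are realised by controls whose average payoff is at least $Z-a_+\Ent^*(\mathbf Y)$.

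We modify such a control around each time $s=s_i$; write $y=y_i$. On $[s-1,s]$ we use the drift $y-X_{s-1}$ and a fresh Brownian motion. The new path arrives at a point $\tilde X$ of law $\sg(\cdot-y)$, independent of the old path. On $[s,s+1]$, if $s<\ell$, we add $X_s-\tilde X$ to the old drift, so that the two paths merge at time $s+1$. The payoff of the new control is at most $G_{s_1}(y_1)+\sum_iW_{s_i,s_{i+1}}(y_i,y_{i+1})+F_{s_j}(y_j)$. It remains to compare it with the old payoff.

The old cost on $[s-1,s]$ is at least $\frac12E_{\mathbf y}|\mu-X_{s-1}|^2$, where $\mu$ is the conditional mean of $X_s$ at time $s-1$. The cost on this interval therefore increases by at most
\[
E_{\mathbf y}\big[(y-\mu)\cdot(y-X_{s-1})\big]=E_{\mathbf y}\big[(y-X_s)\cdot(X_s-X_{s-1})\big]+E_{\mathbf y}|y-X_s|^2 .
\]
On $[s,s+1]$ it increases by
\[
E_{\mathbf y}\big[(X_s-y)\cdot(X_{s+1}-X_s)\big]+\tfrac12E_{\mathbf y}|X_s-\tilde X|^2 .
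\]
The squares are bounded by $C$. The two cross terms vanish after averaging over $\mathbf y$, because $E^*[Y_s|X]=X_s$. The only kicks affected are those at the times $s_i$. Hence
\[
E^*\sd\le a_+\Ent^*(\mathbf Y)+C+\sum_iE^*\big[|\xi_{s_i}(X_{s_i})|+|\sg*\xi_{s_i}(Y_{s_i})|\big].
\]
The variable $\Xi=\max_i\sup_x|\xi_{s_i}(x)|/\sqrt{\log(2+|x|)}$ has Gaussian tails. By Lemma \ref{l:ent}(i), the right side is at most $C(\Xi^2+\log(2+\sum_iE^*|X_{s_i}|))$. Both claims follow from $\E|X_s|\le Ct$.
\end{proof}

\subsection{Tail estimates}

A segment that is much better than average cannot be too frequent, since a longer path would find it.

For two squares of side $r$, let $N_n^\square$ be the maximum of $N_{0,n}(x,y)$ over the points $x$ and $y$ of $\bL$ in the first and in the second square.

\begin{lemma}\label{l:tail}
\begin{enumerate}[label=(\roman*)]
\item $\P(N_n>24\bb(m))\le6n/m$ for all $n,m\ge1$.
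\item For $1\le\tau_0\le n$ and $u\in\R$,
\[
\P(N_n^\square>u)\le4\,\P\big(N_{n+2\tau_0}>u-4b(\tau_0)-2r^2/\tau_0\big).
\]
\item If $T/3\le n\le T$, $\theta\ge\bb(T)$ and $r=\sqrt{T\theta}$, then $\P(N_n^\square>72(\theta+\bb(m)))\le72T/m$ for all $m\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may assume that $m$ is an integer with $m\ge6n$. Put $K=\lfloor m/n\rfloor-2\ge m/2n$, and suppose that the probability is at least $1/2K$. Call $j\in\{1,\dots,K\}$ a success if $N_{jn,(j+1)n}(0,0)>24\bb(m)$, and discard successes by independent coin tosses so that each has probability exactly $1/2K$. Consider the event that $j$ is the first success and that both $N_{0,jn}(0,0)$ and $N_{(j+1)n,m}(0,0)$ are at least $-8\bb(m)$. By independence and \eqref{e:markov}, it has probability at least $(\frac12-\frac18)\cdot\frac1{2K}\cdot\frac78$. These events are disjoint, and each implies $N_{0,m}(0,0)>8\bb(m)$. Their total probability exceeds $1/8$, contradicting \eqref{e:markov}.

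For (ii), extend the straight line through the centres of the two squares to the times $-\tau_0$ and $n+\tau_0$. Join its endpoints to the pair $(x,y)$ attaining $N_n^\square$. The three parabolic costs exceed that of the straight line by at most $2r^2/\tau_0$. The two new $N$-terms are independent of each other and of the kicks in $(0,n]$, and each is at least $-2b(\tau_0)$ with probability at least $1/2$. Now use \eqref{e:super}.

Statement (iii) follows from (i) and (ii) with $\tau_0=n$.
\end{proof}

Conversely, $\bb$ is controlled by the upper quantiles. For $n\ge2$ define $k_n$ by $\bP(k_n)=n^{-30}$, and put $D_n=\psi_n(k_n)-\psi_n(0)$.

\begin{lemma}\label{l:alex}
For $T\ge2$, $\ \bb(T)\le C\big(\log T+\max_{2\le n\le T^3}D_n\big)$.
\end{lemma}

\begin{proof}
Take $t=2n$ and $t_0=0$, and cut at the times $n$ and $2n$. Lemma \ref{l:cut} gives
\[
e(2n)\le2\gamma n+\E N_{0,n}(0,Y_n)+\E N_{n,2n}(Y_n,Y_{2n})+C\log n .
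\]
Both expectations are at most $\psi_n(k_n)+C$. Indeed, the ball of radius $n^5$ contains at most $Cn^{20}$ pairs of points of $\bL$, and $\E(N_n-\psi_n(k_n))_+\le Cn^{1/2-30}$. The event that $Y_n$ or $Y_{2n}$ lies outside this ball has probability at most $Cn^{-4}$, and on it we use \eqref{e:crude}. Thus
\begin{equation}\label{e:alex}
2\Delta_n\le-2\psi_n(0)\le\Delta_{2n}+2D_n+C\log n .
\end{equation}
Since $\Delta_m/m\to0$, iteration gives $\Delta_n\le\sum_{j\ge0}2^{-j}(D_{2^jn}+C\log(2^jn))$. As $D_m\le C\sqrt{m\log m}$, the terms with $2^jn>T^3$ have a bounded sum when $n\le2T$. Finally, $b(n)\le-\psi_n(0)+D_n$ by Lemma \ref{l:ehr}, and we apply \eqref{e:alex} once more.
\end{proof}

\subsection{Segments of the optimal path}

The law of $N$ along the optimal path is biased, because the path selects its endpoints. We control this bias through the entropy of the path, which is small because the path cannot afford to bend.

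Consider three times $1\le a<s<a'\le t$, with gaps $n_1=s-a\ge2$ and $n_2=a'-s\ge2$, and let $\sd$ be their defect. For $y\in\bL$, let $z^*(y)$ and $x^*(y)$ maximise over $\bL$ the functions
\[
z\mapsto G_a(z)-\frac{|y-z|^2}{2n_1},\qquad x\mapsto F_{a'}(x)-\frac{|x-y|^2}{2n_2}.
\]
Let $N^*$ be $N_{a,a'}$ evaluated at a pair maximising $G_a(z)+F_{a'}(x)-|x-z|^2/2(n_1+n_2)$. This pair depends only on the kicks outside $(a,a']$, so $N^*$ has the law of $N_{n_1+n_2}$. Put
\[
\Pi=N_{a,s}(Y_a,Y_s)+N_{s,a'}(Y_s,Y_{a'})-N^*+\sd .
\]

\begin{lemma}\label{l:bend}
For $z\in\{Y_a,z^*(Y_s)\}$ and $x\in\{Y_{a'},x^*(Y_s)\}$,
\[
\frac{n_1n_2}{2(n_1+n_2)}\Big|\frac{x-Y_s}{n_2}-\frac{Y_s-z}{n_1}\Big|^2\le\Pi .
\]
\end{lemma}

\begin{proof}
By \eqref{e:super} and the definition of $N^*$,
\[
Z-\gamma(n_1+n_2)\ge G_a(z)+F_{a'}(x)-\frac{|x-z|^2}{2(n_1+n_2)}+N^* .
\]
By the definitions of $\sd$, $z^*$ and $x^*$, the left side is at most
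\[
G_a(z)+F_{a'}(x)-\frac{|Y_s-z|^2}{2n_1}-\frac{|x-Y_s|^2}{2n_2}+\Pi+N^* .
\]
Subtract the two bounds.
\end{proof}

In the next lemma $C$ is a sufficiently large constant.

\begin{lemma}\label{l:palm}
Let $T\ge C$, $M\ge2$ and $\theta\ge\max(\bb(2T),C\log t)$, and assume that
\[
\bb(m)\le M\theta\,(m/T)^{1/12}\qquad\text{for }T\le m\le T^{13}.
\]
Let $1\le s_0<\dots<s_K\le t$ have gaps in $[T/3,T]$, with $K\ge C\log t$. Put $r=\sqrt{T\theta}$ and $N^{(i)}=N_{s_{i-1},s_i}(Y_{s_{i-1}},Y_{s_i})$.
\begin{enumerate}[label=(\roman*)]
\item Let $r_0\le r$. If $\P(N_n^\square>u)\le p<1$ for all squares of side $r_0$ and all gaps $n$ of the partition, then
\[
\log(1/p)\,\avg_i\P(N^{(i)}>u)\le\sC\big(\log M+\log(r/r_0)\big).
\]
\item If $\bb(K_0T)\le\theta$ for some $K_0>72$, then $\avg_i\P(N^{(i)}>144\theta)\le\sC\log M/\log(K_0/72)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the sequence of squares of the grid $r\Z^2$ that contain $Y_{s_0},\dots,Y_{s_K}$. We claim that
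\begin{equation}\label{e:pathent}
\Ent(\Gamma)\le\sC K\log M .
\end{equation}
First, for every gap $n$ and every $x\ge1$,
\[
\P(N_n^\square>144M\theta x)\le72x^{-12}.
\]
For $x\le T$ this is Lemma \ref{l:tail}(iii) with $m=Tx^{12}$. For $x>T$, Lemmas \ref{l:tail}(ii) and \ref{l:ehr} give the stronger bound $4e^{-cx^2/T}$. For a deterministic sequence $l$ of squares, let $N^\square_i(l)$ be the corresponding maximum in the slab $(s_{i-1},s_i]$, and define
\[
\zeta_i(l)=6\log\max\big(1,N_i^\square(l)/(\sC M\theta)\big).
\]
For a large enough $\sC$ we have $\E e^{\zeta_i(l)}\le2$. By Lemma \ref{l:ent}(ii), the variables $\lambda_i=\log(1+N^{(i)}_+/\theta)$ then satisfy
\[
\sum_i\E\lambda_i\le\sC K\log M+\tfrac16\Ent(\Gamma).
\]

Next, predict the square at time $s_{i+1}$ by linear extrapolation from the two preceding squares. By Lemma \ref{l:bend}, the error, in units of $r$, is at most $\sC(1+\sqrt{\Pi_i/\theta})$, where $\Pi_i$ belongs to the times $s_{i-1},s_i,s_{i+1}$. Since $\E N^*_-$ and $\E\sd$ are at most $\theta$,
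\[
\E\log(1+\Pi_i/\theta)\le\E\lambda_i+\E\lambda_{i+1}+\sC .
\]
The first two squares have entropy at most $C\log t\le K$. The chain rule and Lemma \ref{l:ent}(i) give
\[
\Ent(\Gamma)\le\sC K+3\sum_i\E\lambda_i\le\sC K\log M+\tfrac12\Ent(\Gamma).
\]
The entropy is finite by Lemma \ref{l:spread}, so \eqref{e:pathent} follows.

Passing to squares of side $r_0$ adds at most $\sC K(1+\log(r/r_0))$ to the entropy. Lemma \ref{l:ent}(ii) with $\zeta_i=\log(1/p)\mathbf 1\{N_i^\square>u\}$ now proves (i). Statement (ii) follows from (i) and Lemma \ref{l:tail}(iii) with $m=K_0T$.
\end{proof}

\subsection{The cost of pinning}

We now compare $Z$ with the typical value of a path forced through a given point. Let $(a,a']\subset(0,t]$ and $\cO=\sigma(w_k:k\notin(a,a'])$, and fix $\tau\ge1$. For $a+\tau<s\le a'-\tau$ and $y\in\bL$, define
\begin{equation}\label{e:S}
\begin{aligned}
S_s^-(y)&=\gamma\tau+\max_{z\in\bL}\Big[G_{s-\tau}(z)-\frac{|y-z|^2}{2\tau}\Big],\\
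S_s^+(y)&=\gamma\tau+\max_{z\in\bL}\Big[F_{s+\tau}(z)-\frac{|y-z|^2}{2\tau}\Big].
\end{aligned}
\end{equation}
The first depends only on the kicks up to time $s-\tau$, and the second only on those after time $s+\tau$. If $z^\pm$ are the maximisers, then by \eqref{e:super}
\begin{equation}\label{e:comp}
Z\ge S_s^-(y)+N_{s-\tau,s}(z^-,y)+N_{s,s+\tau}(y,z^+)+S_s^+(y).
\end{equation}
Given $\cO$, and for an $\cO$-measurable point $y$, the four terms are independent and the middle two have the law of $N_\tau$.

Let $m_s^\pm(y)$ be the conditional medians of $S_s^\pm(y)$ given $\cO$. Let $q$ be $\cO$-measurable with
\[
\P(Z>q|\cO)\le\tfrac1{200}\le\P(Z\ge q|\cO).
\]

\begin{lemma}\label{l:pin}
Let $k\ge2$. Almost surely, all but at most $\tau/\bP(k)$ values of $s$ satisfy
\begin{equation}\label{e:pin}
\sup_{y\in\bL}\big[m_s^-(y)+m_s^+(y)\big]+\psi_\tau(k)+\psi_\tau(0)\le q .
\end{equation}
\end{lemma}

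\begin{proof}
We work conditionally on $\cO$. Let $p=\bP(k)$ and $K=\lfloor1/4p\rfloor$, so that $\frac18\le Kp\le\frac14$. If the claim fails, there are times $s_1<\dots<s_K$, at mutual distance at least $\tau$, and points $y_j$ at which the inequality in \eqref{e:pin} is violated.

Call $j$ a success if $N_{s_j-\tau,s_j}(z_j^-,y_j)\ge\psi_\tau(k)$. Discard successes by independent coin tosses so that each has probability exactly $p$, given all that happened up to time $s_j-\tau$. Consider the following three events.
\begin{enumerate}[label=(\alph*)]
\item There is no success before $j$, and $S^-_{s_j}(y_j)\ge m^-_{s_j}(y_j)$.
\item The index $j$ is a success.
\item $N_{s_j,s_j+\tau}(y_j,z_j^+)\ge\psi_\tau(0)$ and $S^+_{s_j}(y_j)\ge m^+_{s_j}(y_j)$.
\end{enumerate}
Event (a) is determined at time $s_j-\tau$ and has probability at least $\frac12-Kp\ge\frac14$. Event (c) depends only on the kicks after $s_j$ and has probability at least $\frac14$. The intersection of the three thus has probability at least $p/16$, and by \eqref{e:comp} it implies $Z>q$. These intersections are disjoint for different $j$. Hence $\P(Z>q|\cO)\ge1/128$, a contradiction.
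\end{proof}

\section{The growth of the fluctuations}\label{s:core}

\subsection{Leaving the weak coupling regime}

The error in Lemma \ref{l:cut} is of order $\log t$. We first show that it is eventually negligible, however weak the noise.

\begin{proposition}\label{p:start}
$\bb(T)/\log T\to\infty$ as $T\to\infty$.
\end{proposition}

\begin{proof}
Suppose that $\bb(T)\le KL$, where $L=\log T$, for some $K$ and arbitrarily large $T$. In this proof constants may depend on $K$, and $t_0=0$. Put $n=\lfloor T^{1/20}\rfloor$, and let $\psi^\circ_m$ be the quantile function of $U_{0,m}(0)$. Note that $\Delta_m\le b(m)\le KL$ for $m\le T$.

\smallskip\noindent\textbf{Step 1: concentration.} Let $n^{1/20}\le m\le n$. Lemma \ref{l:cut}, with $t=m$ and a single cut at time $m$, gives
\[
U_{0,m}(0)\le\max_{y\in\bL}W_{0,m}(0,y)+CL
\]
with probability at least $1-m^{-10}$. We bound the maximum using Lemma \ref{l:tail}(i) for $|y|\le m$ and Gaussian concentration for $|y|>m$. This gives $\P(U_{0,m}(0)>\gamma m+CL)\le2m^{-10}$.

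Since $\psi_m^\circ$ is $C\sqrt m$-Lipschitz, $\E(U_{0,m}(0)-\gamma m-CL)_+\le1$. As $e(m)\ge\gamma m-KL$, it follows that $\psi_m^\circ(0)\ge\gamma m-CL$. Lemma \ref{l:ehr} now yields
\begin{equation}\label{e:subg}
|\psi^\circ_m(k)-\psi^\circ_m(0)|\le C|k|\sqrt L\qquad\text{whenever }\bP(k)\ge2m^{-10}.
\end{equation}
In particular, $\Var U_{0,m}(0)\le CL$ and $|e(m)-\psi_m^\circ(0)|\le C\sqrt L$.

\smallskip\noindent\textbf{Step 2: the path gains little from the landscape ahead.} Let $t=m\in[n^{1/10},n]$. Averages are over $s\in[m/3,2m/3]$. The sets
\[
B_s=\{y:U_{s,m}(y)>\psi^\circ_{m-s}(0)+Ck\sqrt L\}
\]
are one-sided. By \eqref{e:subg}, they have density at most $\bP(k)$ as long as $\bP(k)\ge m^{-9}$. Since $V^2\le CL$, Lemma \ref{l:var}(ii) gives
\[
\avg_s\P(Y_s\in B_s)\le C\big(L^{3/2}\bP(k)\big)^{1/4}.
\]
Integrate over $k$, and use \eqref{e:crude} and the Cauchy--Schwarz inequality for the remaining tail. We obtain $\avg_s\E[U_{s,m}(Y_s)-e(m-s)]\le C\sqrt{L\log L}$.

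By \eqref{e:semi}, $\E U_{s,m}(X_s)\le\E U_{s,m}(Y_s)+C$. Also $\E|\xi_s(X_s)|\le C\sqrt L$. The centred field $\phi_s=\xi_s+U_{s,m}-e(m-s)$ therefore satisfies
\[
\avg_s\E\phi_s(X_s)\le\Theta:=C\sqrt{L\log L}.
\]

Define $\Psi_s(f)=U_{0,s-1}[\cS f](0)$. Let $P_s^0$ be the law of the optimal diffusion for $\Psi_s(0)=U_{0,s-1}(0)$, and let $\rho_s^0$ be its marginal at time $s$. These depend only on the kicks before $s$. We have $Z=\Psi_s(\phi_s)+e(m-s)$. Using $X$ as a control for $\Psi_s(0)$, Lemma \ref{l:two}(ii) gives
\[
a_-\KL(\rho_s|\rho_s^0)+\Psi_s(\phi_s)-\Psi_s(0)\le E^*\phi_s(X_s).
\]
The mean of $\Psi_s(\phi_s)-\Psi_s(0)$ is $e(m)-e(m-s)-e(s-1)$. It is non-negative and equals $\gamma+\Delta_{s-1}+\Delta_{m-s}-\Delta_m$. Hence
\begin{equation}\label{e:two}
\avg_s\E\KL(\rho_s|\rho^0_s)\le C\Theta,\qquad\avg_s(\Delta_{s-1}+\Delta_{m-s})\le\Delta_m+\Theta .
\end{equation}
By the second bound, some $m'\in[m/3-1,2m/3]$ has $\Delta_{m'}\le(\Delta_m+\Theta)/2$. Iterating this from $m=n$, we find $\tau\in[n^{1/10}/4,n^{1/10}]$ with $\Delta_\tau\le\Theta+1$.

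From now on $m=n$. Telescoping gives
\begin{equation}\label{e:small}
\avg_s\big[e(s+\tau)-e(s-1)-e(\tau)\big]\le\gamma+\Delta_\tau+CL\tau/n\le C\Theta .
\end{equation}
The summands are non-negative. We will show that half of them are at least $cL^{0.6}$, which is a contradiction.

\smallskip\noindent\textbf{Step 3: part of $\rho^0_s$ is spread out.} Round the endpoint under $P_s^0$ in the same way as under $P^*$, and let $B_s=\{y:P_s^0(Y_s=y)>L^2/n\}$. These sets are one-sided and $|B_s|\le n/L^2$. By Lemma \ref{l:var}(i), $\avg_s\P(Y_s\in B_s)^2\le C/L$. Combine this with \eqref{e:two}. For at least half of the times $s$, with probability at least $1/2$, we have $P^*(Y_s\notin B_s)\ge1/2$ and $\KL(\rho_s|\rho_s^0)\le C\Theta$. The entropy inequality then gives $P_s^0(Y_s\notin B_s)\ge e^{-C\Theta}$.

For such $s$, the measure $\mu=P^0_s(X_s\in\cdot\,,Y_s\notin B_s)\le\rho_s^0$ depends only on the kicks before $s$. It has total mass at least $e^{-C\Theta}$ with probability at least $1/2$. It gives mass at most $Cr^2L^2/n$ to every ball of radius $r\ge1$.

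\smallskip\noindent\textbf{Step 4: a spread-out law gains a lot.} By Lemma \ref{l:var}(iii), $\Var U_{0,\tau}(0)\ge cL^{2/3}$. Let $k_1=10\sqrt{\log L}$ and $\sigma=(\psi_\tau^\circ(k_1)-\psi_\tau^\circ(0))/k_1$. By Lemma \ref{l:ehr} and \eqref{e:subg}, this variance is at most $\sigma^2+C$. So $\sigma\ge cL^{1/3}$. For $k=L^{0.3}$, convexity gives
\[
h:=\psi^\circ_\tau(k)-e(\tau)\ge k\sigma-C\sqrt L\ge L^{0.63}.
\]
The field $u=U_{s,s+\tau}-e(\tau)$ is independent of $\mu$. Let $\phi:\R\to[0,1]$ be $1$-Lipschitz, equal to $0$ below $h-1$ and to $1$ above $h$. Given $\mu$, the mean of $\int\phi(u)\dd\mu$ is at least $e^{-k^2}\mu(\R^2)$. Its variance is at most $C/\tau+C\tau^6L^2/n\le Cn^{-1/10}$, by Lemma \ref{l:cov} applied to pairs at distance larger than $\tau^3$. Since $k^2+\Theta=o(L)$, Chebyshev's inequality shows that, with probability at least $1/3$,
\[
\rho_s^0\{u\ge h-1\}\ge\tfrac12e^{-k^2-C\Theta}.
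\]
On this event, Lemma \ref{l:two}(iii) gives
\[
\Psi_s(u)-\Psi_s(0)\ge h-1-a_+(k^2+C\Theta+1)\ge L^{0.6}.
\]
On its complement we use $\Psi_s(u)-\Psi_s(0)\ge\int u\,\dd\rho_s^0$, and the right side has $L^1$ norm at most $C\sqrt L$. Finally, by convexity in $\xi_s$,
\[
e(s+\tau)-e(\tau)-e(s-1)=\E[\Psi_s(\xi_s+u)-\Psi_s(0)]\ge\E[\Psi_s(u)-\Psi_s(0)]\ge L^{0.6}/4 .
\]
This contradicts \eqref{e:small}.
\end{proof}

\subsection{One window of scales}

We return to general $t_0$ and put
\[
t_*=\lfloor t^{\delta}\rfloor,\qquad\delta=10^{-8}.
\]
Let $C_*$ be a constant at least $10^6$ times larger than the constants $C$ in Lemmas \ref{l:cut} and \ref{l:palm}. The next proposition is the main step of the proof.

\begin{proposition}\label{p:window}
There is an absolute constant $\Lambda\ge2$ with the following property. For each $M\ge2$ there are $K_0\ge2$, $w_0$ and $c_M>0$, depending only on $M$, such that for all large $t$ the following holds. Let $\tau_0,\tau$ be integers and let $w\ge w_0$. Put $b=b(\tau)$, $T=\lceil\tau e^{\Lambda w}\rceil$ and $T_+=Te^w$, and assume:
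\begin{enumerate}[label=(W\arabic*)]
\item $b=\bb(\tau)\ge C_*\log t$ and $\bb(K_0\tau)\le1.1b$;
\item $1\le\tau_0\le\tau/4$, $\ \bb(\tau_0)\le b/100$ and $\log(\tau/\tau_0)\le w$;
\item $T_+\le t_*^{1/30}$, and $\bb(m)\le Mb\max(1,m/T_+)^{1/12}$ for all $m\le t_*$.
\end{enumerate}
Then there are random sets $A_s^\pm\subset\bL$, for $s\in[t_*,2t_*]$, such that
\begin{equation}\label{e:hit}
\avg_s\P(Y_s\in A_s^-\cup A_s^+)\ge10^{-3}.
\end{equation}
The set $A_s^+$ depends only on the kicks after time $s+\tau$, and $A_s^-$ only on those up to time $s-\tau$. For all $y\in\bL$,
\begin{equation}\label{e:rare}
\P(y\in A_s^+\,|\,w_k,\,k>s+T)\le e^{-c_Mw},\qquad\P(y\in A_s^-\,|\,w_k,\,k\le s-T)\le e^{-c_Mw}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $K_0$ so that the bound in Lemma \ref{l:palm}(ii) is at most $10^{-6}$. The constant $w_0$ is taken large in terms of $M$ and $K_0$. By (W1) and (W3), Lemma \ref{l:palm} applies to partitions of $[t_*,2t_*]$ in two ways: on the scale $\tau$ with $\theta=1.1b$, and on the scale $T$ with $\theta=Mb$.

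\smallskip\noindent\textbf{Step 1: very good segments exist.} We claim that there is $k\le\sC\sqrt w$, with $\sC$ independent of $M$ and $\Lambda$, such that
\begin{equation}\label{e:excellent}
\psi_\tau(k)+\psi_\tau(0)\ge400b .
\end{equation}
By \eqref{e:markov}, $\psi_\tau(0)\ge-2b$. By Lemma \ref{l:tail}(i) with $m=T$, we have $\psi_\tau(\sqrt w)\le24Mb$. Lemma \ref{l:ehr} then gives $\E(\psi_\tau(0)-N_\tau)_+\le26Mb/\sqrt w\le0.04b$. Since $\E(N_\tau)_-=b$, it follows that
\[
\psi_\tau(0)\le-0.96b .
\]

Now cut the path into segments of length $n=\tau-2\tau_0$. Lemma \ref{l:bend} shows that $\Pi\ge0$, that is, $N^{(i)}+N^{(i+1)}\ge N^*-\sd$. Since $\E N^*_-\le1.1b$, we have $N^*>-1.5b$ with probability at least $0.26$. Also $\sd\le0.1b$ with probability at least $0.99$. So with probability at least $1/4$ one of $N^{(i)},N^{(i+1)}$ exceeds $-0.8b$, and
\[
\avg_i\P(N^{(i)}>-0.8b)\ge1/9 .
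\]
For squares of side $r_0=\sqrt{\tau_0b/100}$, Lemma \ref{l:tail}(ii) gives
\[
\P(N_n^\square>-0.8b)\le p:=4\,\P(N_\tau>-0.86b).
\]
By (W2) and $w\ge\log M$, Lemma \ref{l:palm}(i) forces $p\ge e^{-\sC w}$. Hence $\psi_\tau(k_1)\ge-0.86b\ge\psi_\tau(0)+0.1b$ for $k_1=\sC\sqrt w$. By convexity, \eqref{e:excellent} holds with $k=5000k_1$.

We fix $\Lambda$ so that $\bP(k)\ge e^{-(\Lambda-1)w}$.

\smallskip\noindent\textbf{Step 2: the sets $A_s^\pm$.} Divide time into blocks $(a,a']=(jT,(j+1)T]$. Call $s$ \emph{central} if $s-a\in[T/3,2T/3]$ for the block containing it. Central times form a proportion at least $0.3$ of $[t_*,2t_*]$. For other times we let $A_s^\pm$ be empty.

For central $s$ we use the notation of Lemmas \ref{l:bend} and \ref{l:pin} for the times $a,s,a'$. Put $r=\sqrt{TMb}$ and let $\lambda$ be an absolute constant, to be fixed in Step 4. We localise \eqref{e:S} by setting
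\begin{align*}
\tilde S_s^+(y)&=\gamma\tau+\max_{z,x}\Big[-\frac{|y-z|^2}{2\tau}+W_{s+\tau,a'}(z,x)+F_{a'}(x)\Big],&&|x-x^*(y)|\le\lambda r,\\
\tilde S_s^-(y)&=\gamma\tau+\max_{z,x}\Big[G_a(x)+W_{a,s-\tau}(x,z)-\frac{|y-z|^2}{2\tau}\Big],&&|x-z^*(y)|\le\lambda r,
\end{align*}
where $z,x\in\bL$. By \eqref{e:super}, $\tilde S_s^\pm\le S_s^\pm$. The conditional medians given $\cO$ therefore satisfy $\tilde m_s^\pm\le m_s^\pm$. Define
\[
A_s^\pm=\{y\in\bL:\tilde S_s^\pm(y)>\tilde m_s^\pm(y)+b\}.
\]
These sets have the required measurability.

\smallskip\noindent\textbf{Step 3: the sets are sparse.} We treat the sign $+$; the other case is identical. Condition on the kicks after time $a'$. Then $\tilde S_s^+(y)$ is a convex function of the kicks in $(s+\tau,a']$. Let
\[
\mathsf h=\gamma(a'-s)+F_{a'}(x^*(y))-\frac{|x^*(y)-y|^2}{2(a'-s)} .
\]
Choosing $x=x^*(y)$, and $z$ next to the straight line from $y$ to $x$, we get $\tilde m_s^+(y)\ge\mathsf h-2Mb-C\ge\mathsf h-3Mb$.

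For an upper bound, let $(z,x)$ be the maximising pair. By \eqref{e:super} and the definition of $x^*$,
\[
\tilde S_s^+(y)+N_{s,s+\tau}(y,z)\le W_{s,a'}(y,x)+F_{a'}(x)\le\mathsf h+\max_{|x'-x^*(y)|\le\lambda r}N_{s,a'}(y,x').
\]
The term $N_{s,s+\tau}(y,z)$ is independent of $\tilde S_s^+(y)$ and is at least $-2b$ with probability at least $1/2$. Cover the ball by $\sC$ squares of side $r$ and apply Lemma \ref{l:tail}(iii) with $m=T_+$. The conditional probability that $\tilde S_s^+(y)>\mathsf h+146Mb$ is then at most $\sC e^{-w}\le\bP(\sqrt w)$.

The conditional quantile function of $\tilde S_s^+(y)$ thus increases by at most $150Mb$ between $0$ and $\sqrt w$. By convexity, it increases by at most $b$ between $0$ and $\sqrt w/150M$. Hence $y\in A_s^+$ has conditional probability at most $\bP(\sqrt w/150M)\le e^{-c_Mw}$. Since $a'\le s+T$, this proves \eqref{e:rare}.

\smallskip\noindent\textbf{Step 4: the path hits the sets.} Averaged over central $s$, each of the following statements fails with probability at most $10^{-4}$.
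\begin{enumerate}[label=(\alph*)]
\item The inequality \eqref{e:pin} holds, with $k$ from Step 1.
\item The defect of the five times $a,s-\tau,s,s+\tau,a'$ is at most $b$.
\item Both $N_{s-\tau,s}(Y_{s-\tau},Y_s)$ and $N_{s,s+\tau}(Y_s,Y_{s+\tau})$ are at most $159b$.
\item $|Y_a-z^*(Y_s)|\le\lambda r$ and $|Y_{a'}-x^*(Y_s)|\le\lambda r$.
\end{enumerate}
For (a), Lemma \ref{l:pin} allows at most $\tau/\bP(k)\le Te^{-w}$ exceptions in each block. Statement (b) follows from Lemma \ref{l:cut} and (W1). For (c), apply Lemma \ref{l:palm}(ii) to each residue class modulo $\tau$.

For (d), apply Lemma \ref{l:palm}(ii) on the scale $T$ to the partition $\{jT,jT+u\}_j$, for each offset $u\in[T/3,2T/3]$. Together with $\E N^*_-+\E\sd\le2Mb$, this gives $\Pi\le\sC Mb$ outside an event of averaged probability $10^{-4}$. Now compare the choices $x=Y_{a'}$ and $x=x^*(Y_s)$ in Lemma \ref{l:bend}, and likewise the two choices of $z$. Both distances in (d) are at most $\sC\sqrt{T\Pi}$, so (d) holds for a suitable absolute $\lambda$.

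Since $\P(Z\ge q)\ge1/200$, the event that $Z\ge q$ and (a)--(d) hold has averaged probability at least $4\cdot10^{-3}$. On this event, with $y=Y_s$,
\[
\tilde m_s^-(y)+\tilde m_s^+(y)+400b\ \le\ q\ \le\ Z\ \le\ \tilde S_s^-(y)+\tilde S_s^+(y)+319b .
\]
The first inequality uses (a) and \eqref{e:excellent}, and the last uses (b)--(d). Thus $Y_s\in A_s^-\cup A_s^+$, which proves \eqref{e:hit}.
\end{proof}

\section{Proof of the main results}\label{s:main}

\subsection{The growth exponent: proof of Theorem \ref{t:growth}}

We must show that $V\ge t^\chi$ for large $t$. Let $\eps>0$ be the absolute constant of Lemma \ref{l:select}. We distinguish two cases.

\medskip\noindent\textbf{Slow growth: $\bb(t_*)\le t_*^\eps$.} Lemma \ref{l:select} provides windows $(\tau_j,T_j,w_j)$, $1\le j\le n$. They satisfy the assumptions of Proposition \ref{p:window} with an absolute constant $M$, and
\[
T_j\le\tau_{j+1},\qquad w_j\ge10^5/c_M,\qquad\cW:=\sum_jw_j\ge\sC^{-1}\log t_* .
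\]
Let $A^\pm_{j,s}$ be the corresponding sets, and define
\[
\Sigma_s^\pm(y)=\sum_jw_j\mathbf 1\{y\in A_{j,s}^\pm\},\qquad B_s^\pm=\{y:\Sigma_s^\pm(y)\ge10^{-4}\cW\}.
\]
Each of the two families $B^+$ and $B^-$ is one-sided. Since $T_j\le\tau_{j+1}$, we can apply \eqref{e:rare} successively for $j=1,2,\dots$, which gives
\[
\E\big[e^{c_M\Sigma_s^\pm(y)}\,\big|\,\cE\big]\le2^n\le e^{10^{-5}c_M\cW}.
\]
Hence $\P(y\in B_s^\pm|\cE)\le\exp(-9\cdot10^{-5}c_M\cW)$.

On the other hand, \eqref{e:hit} shows that $\avg_s\E\Sigma_s^\pm(Y_s)\ge5\cdot10^{-4}\cW$ for one of the two signs. As $\Sigma_s^\pm\le\cW$, that sign has $\avg_s\P(Y_s\in B_s^\pm)\ge10^{-4}$. By Lemma \ref{l:var}(ii),
\[
V^2(1+V)\ge c\exp(9\cdot10^{-5}c_M\cW)\ge c\,t_*^{1/\sC}.
\]

\medskip\noindent\textbf{Fast growth: $\bb(t_*)>t_*^\eps$.} We may assume that $V\le t_*$. Define $k_*$ by $\bP(k_*)=t_*^{-10^6}$. By Lemma \ref{l:alex}, there is $2\le\tau\le t_*^3$ with
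\[
D:=\psi_\tau(k_*)-\psi_\tau(0)\ge c\,t_*^\eps .
\]
Write $\psi=\psi_\tau$ and $t'=t_*^{2\cdot10^7}$, so that $2t'+\tau\le t$. Averages are now over $s\in[t',2t']$.

Apply Lemma \ref{l:pin} with $(a,a']=(0,t]$ and $k=4k_*$. We can then take $\cO=\cE$, because no other kicks enter the problem. The number of exceptional times is at most $t_*^{3+17\cdot10^6}=o(t')$. By convexity, $\psi(4k_*)+\psi(0)\ge2\psi(k_*)+2D$. At every other time we therefore have
\begin{equation}\label{e:fast1}
m_s^-(y)+m_s^+(y)\le q-2\psi(k_*)-2D\qquad\text{for all }y .
\end{equation}

Observe the path $Y$ at the times of a residue class modulo $\tau$. By Lemmas \ref{l:spread} and \ref{l:ent}(i), its entropy given $\cE$ is at most $8\log t_*$ per step. By Lemma \ref{l:ent}(ii), the averaged probability that a segment has $N>\psi(k_*)$ is at most $10^{-5}$. Moreover, the defect of $s-\tau,s,s+\tau$ is at most $D/2$ with probability $1-o(1)$. So with averaged probability at least $4\cdot10^{-3}$, \eqref{e:fast1} holds and
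\begin{equation}\label{e:fast2}
S_s^-(Y_s)+S_s^+(Y_s)\ge q-2\psi(k_*)-D/2 .
\end{equation}

Let $\psi_{s,y}^\pm$ be the conditional quantile functions of $S_s^\pm(y)$ given $\cE$. Define $k_0$ by $\bP(k_0)=D^{-1/20}$, and put $B_s^\pm=\{y:S_s^\pm(y)>\psi^\pm_{s,y}(k_0)\}$. If $\avg_s\P(Y_s\in B_s^\pm)\ge10^{-3}$ for one of the signs, then Lemma \ref{l:var}(ii) gives $V^2(1+V)\ge cD^{1/20}$, and we are done.

Otherwise, for some $s$, with probability at least $2\cdot10^{-3}$ both \eqref{e:fast1} and \eqref{e:fast2} hold and $Y_s\notin B_s^-\cup B_s^+$. Consequently, on an $\cE$-measurable event of at least this probability, there is an $\cE$-measurable point $y$ for which the convex function $\varphi=\psi_{s,y}^-+\psi_{s,y}^+$ satisfies
\[
\varphi(0)\le q-2\psi(k_*)-2D,\qquad\varphi(k_0)\ge q-2\psi(k_*)-D/2 .
\]
By convexity, $\varphi(3k_0)\ge q-2\psi(k_*)+5D/2$. In \eqref{e:comp}, require that $S_s^\pm(y)\ge\psi^\pm_{s,y}(3k_0)$ and that both $N$-terms be at least $\psi(0)=\psi(k_*)-D$. This shows that, on the above event,
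\[
\P(Z\ge q+D/2\,|\,\cE)\ge\tfrac14\bP(3k_0)^2\ge\frac1{4D}.
\]
Since $\P(Z\le q|\cE)\ge0.99$, we conclude that $V^2\ge cD$.

\medskip
In every case $V\ge c\,t_*^{1/\sC}$. The exponent is absolute, because $Q$ and $\varrho$ have entered only through prefactors and through the size of $t$. Since $t_*=\lfloor t^\delta\rfloor$, the theorem follows. \qed

\subsection{The roughness exponent: proof of Theorem \ref{t:rough}}

Let $x$ be the given point, let $\tilde x$ be its image under the change of variables of Section \ref{s:prel}, and let $\ell\ge|x|^{1/2}$ be the given time. Apply the previous results with $t=\lfloor|x|^{1/2}\rfloor$ and $t_0=\ell-t$. By stationarity, Lemma \ref{l:cov} and Theorem \ref{t:growth},
\begin{align*}
\E\big(U_{0,\ell}(\tilde x)-U_{0,\ell}(0)\big)^2&\ge\E\Var\big(U_{0,\ell}(\tilde x)-U_{0,\ell}(0)\,\big|\,\cE\big)\\
&\ge2V^2-Ct^2/|\tilde x|\ \ge\ 2t^{2\chi}-C .
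\end{align*}
For large $|x|$ the right side is at least $|x|^\chi$. \qed

\appendix

\section{The choice of the windows}

We use only that $\bb$ is non-decreasing, together with Proposition \ref{p:start}.

\begin{lemma}\label{l:select}
There are absolute constants $M\ge2$ and $\eps>0$ with the following property. If $t$ is large and $\bb(t_*)\le t_*^\eps$, there is a family of windows $(\tau_j,T_j,w_j)$ satisfying the assumptions of Proposition \ref{p:window}, with $T_j\le\tau_{j+1}$, $w_j\ge10^5/c_M$ and $\sum_jw_j\ge\sC^{-1}\log t_*$.
\end{lemma}

\begin{proof}
Let $\Lambda'=4(\Lambda+3)$, $J=\lceil4\Lambda'\rceil$ and $M=100^J$. This fixes $K_0$, $w_0$ and $c_M$. Put $L=\log t_*$ and $\varphi(x)=\log\bb(e^x)$, and define
\[
n_k=\min\{n:\bb(n)\ge100^k\},\qquad x_k=\min(\log n_k,L/30),\qquad s_k=x_{k+J}-x_k .
\]
Let $k_0$ be the least integer with $100^{k_0}\ge C_*\log t$. By Proposition \ref{p:start}, $x_{k_0+J}=o(L)$. Each gap $x_{k+1}-x_k$ with $k\ge k_0+J$ is contained in $J$ of the intervals $[x_k,x_{k+J}]$ with $k\ge k_0$. Hence
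\[
\sum_{k\ge k_0}s_k\ge0.9\,JL/30 .
\]

Let $s_*$ be a large absolute constant. Call $k\ge k_0$ \emph{good} if the following three conditions hold.
\begin{enumerate}[label=(\alph*)]
\item $x_k-x_{k-1}\le s_k/\Lambda'$.
\item $s_k\ge s_*$.
\item Some $x\in[x_k+s_k/2,x_{k+J})$ satisfies $\varphi(x+u)-\varphi(x)\le u/12$ for all $0<u\le L-x$.
\end{enumerate}
The sum of $s_k$ over the indices violating (a) is at most $\Lambda'L/30\le\frac14JL/30$. At most $\eps L$ indices have $s_k>0$, so those violating (b) contribute at most $s_*\eps L$. By the Hardy--Littlewood maximal inequality for the measure $\dd\varphi$, the points $x$ at which the bound in (c) fails form a set of measure at most $\sC(\varphi(L)-\varphi(0))\le\sC\eps L$. The intervals overlap at most $J$ times, so the indices violating (c) contribute at most $\sC J\eps L$.

For small $\eps$, the good indices therefore have $\sum s_k\ge\frac14JL/30$. Some residue class modulo $J$ contains good indices with $\sum s_k\ge L/120$. Their intervals $[x_k,x_{k+J})$ are disjoint. It remains to place in each of them a window with $w=2s_k/\Lambda'$.

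On $[x_k,x_{k+J})$ we have $100^k\le e^\varphi<100^{k+J}$. Consider the scales $n_kK_0^i$ with $0\le i\le50J$. For large $s_*$ their logarithms, and that of the next one, lie in this interval. Since $1.1^{50}>100$, one of these scales, $\tau'$, satisfies $\bb(K_0\tau')\le1.1\bb(\tau')$. Choose $\tau\le\tau'$ with $b(\tau)=\bb(\tau')$. Then $\tau\ge n_k$ and (W1) holds.

Let $\tau_0=\lfloor(n_{k-1}-1)/4\rfloor$, which is positive for large $t$. Then $\bb(\tau_0)<100^{k-1}\le b/100$. By (a), $\log(\tau/\tau_0)\le s_k/\Lambda'+\sC\le w$ for large $s_*$. This is (W2).

Finally,
\[
\log T_+\le x_k+(\Lambda+3)w=x_k+s_k/2 .
\]
So $T_+\le e^x\le t_*^{1/30}$ for the point $x$ in (c). Since $\bb(e^x)\le Mb$, condition (c) gives (W3). The required lower bounds on $w$ hold for large $s_*$, and $\sum w\ge L/(60\Lambda')$.
\end{proof}

\end{document}
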